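\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,dsfont}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bp}{\begin{proof}}
\newcommand{\ep}{\end{proof}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\un}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\mathchardef\mhyph="2D
\newcommand{\ind}[1]{{\mathrm{ind}\mhyph#1}}
\newcommand{\Zc}[1]{\mathcal{Z}(\ind{#1})}
\newcommand{\modQ}{\mathrm{mod}\mhyph Q}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
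\DeclareMathOperator{\Tub}{Tub}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\BrPic}{BrPic}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The Drinfeld centre of a C$^*$-tensor category determines its Morita class}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{C$^*$-tensor category; Drinfeld centre; tube algebra; Morita equivalence; Brauer--Picard group}

\begin{abstract}
We prove that two rigid C$^*$-tensor categories, with any number of simple objects, are weakly Morita equivalent if and only if the unitary Drinfeld centres of their ind-completions are equivalent as linear braided categories. This solves a problem of Neshveyev and Yamashita. Every unitary braided equivalence of the centres comes from a unique invertible bimodule category, so the Brauer--Picard group is the group of braided autoequivalences of the centre. We also describe all normal unitary braided functors between centres, and all Lagrangian algebras in a centre.
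\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with how much of a rigid C$^*$-tensor category $\CC$ is remembered by the representations of its tube algebra. These form a category equivalent to the unitary Drinfeld centre $\Zc{\CC}$ of the category of ind-objects~\cite{PSV}, and therefore carry a tensor product and a braiding. Neshveyev and Yamashita~\cite{NYtube} showed that a Morita context between $\CC$ and $\DD$ produces an imprimitivity bimodule between the tube algebras, and with it a braided equivalence $\Zc{\DD}\to\Zc{\CC}$. We prove the converse: every unitary braided equivalence of the centres is produced in this way, by a unique context.

\smallskip

For fusion categories the relation between centres and Morita theory is well understood. Morita invariance of the centre goes back to Schauenburg~\cite{Sch} and M\"uger~\cite{Mu1}. Etingof, Nikshych and Ostrik proved that the centre is a complete invariant~\cite[Theorem~3.1]{ENO11}, and that braided equivalences of centres correspond to invertible bimodule categories~\cite[Theorem~1.1]{ENO10}. Davydov, M\"uger, Nikshych and Ostrik matched indecomposable module categories with Lagrangian algebras in the centre~\cite[Proposition~4.8]{DMNO}. Through the work of Davydov and Nikshych~\cite{DN}, Ostrik and Utiralova~\cite{OU}, and Shimizu and Yadav~\cite{SY}, these three theorems are now known for finite tensor categories that need not be semisimple. All of this requires finitely many simple objects, which excludes infinite compact quantum groups and subfactors of infinite depth. For infinite C$^*$-tensor categories, a characterisation of Morita equivalence through the centre was posed as a problem in the introduction to~\cite{NYmor}.

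The method of Etingof, Nikshych and Ostrik, which is also our starting point, is to move the canonical commutative algebra from the centre of $\DD$ to the centre of $\CC$ and to cut an indecomposable algebra in $\CC$ out of it. Several of its ingredients are missing in the infinite case. The centre is not rigid and in general not semisimple, the canonical algebra has no unit, and there are no global dimensions to compare. It is not even clear that an equivalence of the centres respects the Fell topology. What survives is that the canonical algebra has a \emph{bounded} multiplication. We show that this forces it to have a direct summand of finite length, and we replace the dimension count by a direct analysis of the regular half-braidings. In this way we obtain analogues of all three theorems for arbitrary rigid C$^*$-tensor categories.

\smallskip

Here is an outline of the contents. Section~\ref{sec:prelim} collects the results that we take from the literature. In Section~\ref{sec:reg} we set up the algebraic structure of the regular half-braidings and prove the finiteness result just mentioned.

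In Section~\ref{sec:functors} we determine all normal unitary braided functors $\Zc{\DD}\to\Zc{\CC}$. Each of them comes from a Morita equivalence between $\CC$ and a product $\DD\boxtimes\EE$, and $\EE$ is trivial when the functor is an equivalence (Theorem~\ref{thm:functors}). This is the main result of the paper.

In Section~\ref{sec:morita} we prove that the context is unique (Theorem~\ref{thm:unique}), which gives $\BrPic(\CC)\cong\Aut^{\mathrm{br}}(\Zc{\CC})$. We then remove the unitarity assumption, so that the centre is a complete Morita invariant already as a linear braided category (Theorem~\ref{thm:iff}), and we apply this to Drinfeld doubles of compact quantum groups. Lagrangian algebras are classified in Section~\ref{sec:lagr} (Theorem~\ref{thm:lagr}).

\bigskip

\section{Preliminaries}\label{sec:prelim}

\subsection{Ind-objects and centres}

Our conventions are those of~\cite{NYdr,NYtube}. Rigid C$^*$-tensor categories and rigid C$^*$-$2$-categories are essentially small, have simple units, finite direct sums and subobjects, and are treated as strict. The tensor structures of unitary tensor functors are usually suppressed in formulas.

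A rigid C$^*$-$2$-category $\BB$ consists of categories $\BB_{st}$, indexed by a finite set of $0$-cells, with products $\BB_{rs}\times\BB_{st}\to\BB_{rt}$. Tensor categories are the case of one $0$-cell. We call $\BB$ \emph{connected} if all $\BB_{st}$ are nonzero. We fix representatives $U_k$, $k\in I_{st}$, of the simple objects of $\BB_{st}$, with dimensions $d_k$ and standard solutions $(R_k,\bar R_k)$ of the conjugate equations, and consider the isometries
$$
r_k=d_k^{-1/2}R_k\colon\un\to\bar U_k\otimes U_k .
$$
The index $e$ stands for the unit object, and $r_e=\iota$.

An ind-object is a possibly infinite orthogonal direct sum of simple objects. Endomorphism algebras of ind-objects are von Neumann algebras, the tensor product is normal in each variable, and $\Mor(\un,X)$ is a Hilbert space. A unitary functor is \emph{normal} if it is normal on endomorphism algebras, which is automatic for equivalences. A unitary tensor functor between rigid categories has an essentially unique normal extension to ind-objects, denoted by the same letter.

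An ind-object $X$ that has a conjugate is of finite length~\cite[Section~3.1]{NYdr}. Indeed, if projections $f$ onto subobjects of finite length increase to $\iota_X$, the conjugate equations give $\|\iota-f\|\le\|\bar R\|\,\|(\iota\otimes(\iota-f))R\|\to0$.

An object of the centre $\Zc{\BB}$ is a family $Z=(Z_s)_s$, $Z_s\in\ind{\BB_{ss}}$, with natural unitaries $c_X=c^Z_X\colon X\otimes Z_t\to Z_s\otimes X$, $X\in\ind{\BB_{st}}$, such that $c_{X\otimes X'}=(c_X\otimes\iota)(\iota\otimes c_{X'})$. It is enough to specify $c_X$ for $X\in\BB_{st}$. We write $c_k$ for $c_{U_k}$. The tensor product and the braiding are given by
$$
c^{Z\otimes Z'}_X=(\iota\otimes c^{Z'}_X)(c^Z_X\otimes\iota),\qquad\sigma_{Z,Z'}=c^{Z'}_Z .
$$
We will often use that $\sigma_{Z,Z'}$ is natural in $Z$ with respect to \emph{all} morphisms of ind-objects. A unitary monoidal equivalence $\Phi$ of rigid categories induces a braided equivalence $\Phi_*$ of the centres.

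\subsection{Morita contexts}

Let $\res_s\colon\Zc{\BB}\to\Zc{\BB_{ss}}$ be the forgetful functor, which is braided. The category $\Zc{\BB}$ is equivalent to the representation category of the tube algebra $\Tub(\BB)=\bigoplus_{s,t}\Tub(\BB)^{st}$, and $\res_s$ corresponds to cutting down to the corner $\Tub(\BB)^{ss}=\Tub(\BB_{ss})$, see \cite[Proposition~3.14]{PSV} and \cite[Proposition~4.2]{NYtube}.

\begin{theorem}[{\cite[Theorem~4.3 and Corollary~4.4]{NYtube}}]\label{thm:NY}
If $\BB$ is connected, then $\Tub(\BB)^{st}\Tub(\BB)^{ts}=\Tub(\BB_{ss})$, the completion of $\Tub(\BB)^{st}$ is a $C^*(\Tub(\BB_{ss}))$-$C^*(\Tub(\BB_{tt}))$-imprimitivity bimodule, and every $\res_s$ is a unitary monoidal equivalence.
\end{theorem}

This is stated in~\cite{NYtube} for two $0$-cells. The first assertion involves only two $0$-cells at a time, and the deduction of the others from it does not depend on their number. It follows that restriction to any nonempty set of $0$-cells is also an equivalence of the centres.

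A \emph{Morita context} between $\CC$ and $\DD$ is a pair $(\BB,\Phi)$, where $\BB$ is connected with $0$-cells $0,1$, $\BB_{00}=\CC$, and $\Phi\colon\DD\to\BB_{11}$ is a unitary monoidal equivalence. If one exists, $\CC$ and $\DD$ are \emph{weakly Morita equivalent}. The $\CC$-$\DD$-bimodule categories of the form $\BB_{01}$ are called \emph{invertible}. A context defines a unitary braided equivalence
$$
\Theta_{\BB,\Phi}=\res_0\circ\res_1^{-1}\circ\,\Phi_*\colon\Zc{\DD}\to\Zc{\CC}.
$$

\subsection{\texorpdfstring{$Q$}{Q}-systems}\label{ssec:Q}

By a $Q$-system in $\CC$ we mean an algebra $(Q,m,v)$ with $mm^*=\iota$ and $m^*m=(m\otimes\iota)(\iota\otimes m^*)$. This differs from the convention of~\cite{NYtube} by a rescaling. It is \emph{irreducible} if $\CC(\un,Q)=\C v$, and then it is automatically simple and standard, see \cite{Mu1} and \cite[Section~2]{NYmor}. A left module is unitary if its action $m^l$ is a coisometry with $m^{l*}m^l=(m\otimes\iota)(\iota\otimes m^{l*})$, and similarly on the right. The product $M\otimes_QN$ is the range of the projection $(m^r\otimes\iota)(\iota\otimes m^{l*})$ on $M\otimes N$.

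For irreducible $Q$ the unitary modules form a connected rigid C$^*$-$2$-category $\BB^Q$, in which $\BB^Q_{00}=\CC$, $\BB^Q_{01}=\modQ$, and $\BB^Q_{11}=\CC_Q$ is the category of bimodules. Any connected $\BB$ with $0$-cells $0,1$ is equivalent to $\BB^Q$, where $Q=X\otimes\bar X$ for an arbitrary simple $X\in\BB_{01}$, see \cite[Section~4.1]{NYtube}. Unitary $Q$-bimodules in $\ind{\CC}$ are summands of free bimodules, so they are the same as ind-objects of~$\CC_Q$.

For $\BB^Q$ the equivalence $\Sigma=\res_1\circ\res_0^{-1}\colon\Zc{\CC}\to\Zc{\CC_Q}$ is Schauenburg's induction \cite[Remark~4.5]{NYtube}, which has the following form. The bimodule $\Sigma(W)$ is $W\otimes Q$, with right action $\iota\otimes m$ and left action $(\iota\otimes m)(c_Q\otimes\iota)$. For a bimodule $M$ we identify $\Sigma(W)\otimes_QM$ with $W\otimes M$ by means of $\iota_W\otimes m^l$. For $M=\Sigma(W')$ this gives the tensor structure of $\Sigma$. The half-braiding $M\otimes_Q\Sigma(W)\to W\otimes M$ is induced by
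\begin{equation}\label{eq:Sch}
(\iota_W\otimes m^r)(c_M\otimes\iota_Q)\colon M\otimes W\otimes Q\to W\otimes M .
\end{equation}

\bigskip

\section{Regular half-braidings and Frobenius algebras}\label{sec:reg}

\subsection{Regular half-braidings}

Let $\BB$ be connected, and fix a $0$-cell $t$. For $X\in\BB_{rs}$, $k\in I_{st}$, $l\in I_{rt}$ and $u\colon U_l\to X\otimes U_k$, define $\tilde u\colon\bar U_k\to\bar U_l\otimes X$ by
$$
(\tilde u\otimes\iota)r_k=(\iota\otimes u)r_l .
$$
The map $u\mapsto\tilde u$ takes orthonormal bases of isometries to orthonormal bases of isometries. For $Y\in\ind{\BB_{tt}}$ put
$$
J(Y)_s=\bigoplus_{k\in I_{st}}U_k\otimes Y\otimes\bar U_k,\qquad
c_{X,lk}=\sum_u u^*\otimes\iota_Y\otimes\tilde u\colon X\otimes U_k\otimes Y\otimes\bar U_k\to U_l\otimes Y\otimes\bar U_l\otimes X,
$$
where $u$ runs over such a basis. The matrices $(c_{X,lk})_{l,k}$ form a unitary half-braiding, see \cite[Section~3.2]{NYdr} and \cite[Proposition~4.8]{NYtube}. We get a normal unitary functor $J\colon\ind{\BB_{tt}}\to\Zc{\BB}$, and we write $L=J(\un)$. Until Section~\ref{sec:lagr} we use $J$ only for tensor categories.

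For $Y,Y'\in\ind{\BB_{tt}}$ and $Z\in\Zc{\BB}$, define
$$
\mu_{Y,Y'}\colon J(Y)\otimes J(Y')\to J(Y\otimes Y'),\qquad\kappa_{Z,Y}\colon J(Z\otimes Y)\to Z\otimes J(Y)
$$
as follows, where in the argument of $J$ we write $Z$ for $Z_t$. On the summand $U_k\otimes Y\otimes\bar U_k\otimes U_{k'}\otimes Y'\otimes\bar U_{k'}$ the first morphism is $\delta_{kk'}\,\iota\otimes r_k^*\otimes\iota$. The second one is the unitary $\bigoplus_kc^Z_k\otimes\iota_Y\otimes\iota$. Both are natural in their two variables. For fusion categories they are the familiar lax tensor structure and projection formula for the adjoint of the forgetful functor. In general $J$ is not such an adjoint, so we verify their properties directly.

\begin{lemma}\label{lem:identities}
The morphisms $\mu$ and $\kappa$ belong to $\Zc{\BB}$. For all admissible subscripts we have
\begin{equation}\label{eq:frob}
\mu\mu^*=\iota,\qquad\mu(\mu\otimes\iota)=\mu(\iota\otimes\mu),\qquad\mu^*\mu=(\mu\otimes\iota)(\iota\otimes\mu^*).
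\end{equation}
Furthermore,
\begin{align}
\mu_{Y,\un}\,\sigma_{L,J(Y)}&=\mu_{\un,Y},\label{eq:comm}\\
\kappa_{Z,Y\otimes Y'}\,\mu_{Z\otimes Y,Y'}&=(\iota_Z\otimes\mu_{Y,Y'})(\kappa_{Z,Y}\otimes\iota),\label{eq:k1}\\
\kappa_{Z,Y}\,J(c^Z_Y)\,\mu_{Y,Z}&=(\iota_Z\otimes\mu_{Y,\un})(\sigma_{J(Y),Z}\otimes\iota_L)(\iota\otimes\kappa_{Z,\un}),\label{eq:k2}\\
\kappa_{Z\otimes Z',Y}&=(\iota_Z\otimes\kappa_{Z',Y})\,\kappa_{Z,Z'\otimes Y}.\label{eq:k3}
\end{align}
\end{lemma}

\bp
On the summand with indices $k,k'$, the morphism $(\mu\otimes\iota_X)c_X^{J(Y)\otimes J(Y')}$ equals
$$
\sum_{l,u,w}u^*\otimes\iota_Y\otimes\big(r_l^*(\iota\otimes w^*)(\tilde u\otimes\iota)\big)\otimes\iota_{Y'}\otimes\tilde w,
$$
where $u\colon U_l\to X\otimes U_k$ and $w\colon U_l\to X\otimes U_{k'}$ run over orthonormal bases. The middle factor is a morphism $\bar U_k\otimes U_{k'}\to\un$, so it vanishes unless $k=k'$. If $k=k'$, composing with $r_k$ shows that it equals $\delta_{uw}r_k^*$. Hence the sum is the corresponding component of $c_X^{J(Y\otimes Y')}(\iota_X\otimes\mu)$. That $\kappa$ intertwines the half-braidings follows from
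$$
(\iota_Z\otimes u^*)(c^Z_X\otimes\iota)(\iota_X\otimes c^Z_k)=c^Z_l(u^*\otimes\iota_Z).
$$

Identities \eqref{eq:frob}, \eqref{eq:k1} and \eqref{eq:k3} are immediate from the definitions. By naturality of $c^Z$ with respect to~$r_k^*$, both sides of \eqref{eq:k2} equal $\delta_{kk'}(c^Z_{U_k\otimes Y}\otimes\iota)(\iota\otimes r_k^*\otimes\iota)$ on the summand with indices $k,k'$.

Finally, on $(U_l\otimes\bar U_l)\otimes(U_k\otimes Y\otimes\bar U_k)$ the left side of \eqref{eq:comm} is
$$
\sum_uu^*\otimes\iota_Y\otimes(r_l^*\otimes\iota)\tilde u,\qquad u\colon U_l\to U_l\otimes\bar U_l\otimes U_k .
$$
The last factor maps $\bar U_k$ to $\bar U_l$, so it vanishes for $k\ne l$. For $k=l$ choose a basis containing $u_0=\iota\otimes r_l$. Then $\tilde u_0=r_l\otimes\iota$, so the last factor is $\tilde u_0^*\tilde u=\delta_{uu_0}\iota$. The sum reduces to $u_0^*\otimes\iota\otimes\iota$, which is $\mu_{\un,Y}$.
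\ep

Let $j_Y\colon Y\to J(Y)_t$ be the inclusion of the summand $k=e$, and put $j=j_\un$. These isometries are natural in $Y$, but they are only morphisms of ind-objects. The definitions give
\begin{equation}\label{eq:j}
\mu_{Y,Y'}^*j_{Y\otimes Y'}=j_Y\otimes j_{Y'},\qquad\mu_{\un,Y}(j\otimes\iota)=j_Yj_Y^*,\qquad\kappa_{Z,Y}\,j_{Z\otimes Y}=\iota_Z\otimes j_Y,
\end{equation}
and, for $k\in I_{tt}$,
\begin{equation}\label{eq:cj}
c^{J(Y)}_k(\iota\otimes j_Y)=\iota_{U_k}\otimes\iota_Y\otimes r_k,\qquad(j^*\otimes\iota)c^L_{\bar U_k}=r_k^*\otimes\iota_{\bar U_k}.
\end{equation}
In \eqref{eq:cj} the first morphism lands in the $k$th summand of $J(Y)\otimes U_k$, and the second vanishes outside the $k$th summand of $\bar U_k\otimes L$. In particular, for $Y\in\ind{\BB_{tt}}$ the morphism $(j^*\otimes\iota)c^L_Y(\iota\otimes j)$ is the projection onto the $\un$-isotypic component of $Y$.

\subsection{Frobenius algebras without units}

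By a \emph{commutative Frobenius algebra} in $\Zc{\CC}$ we mean a nonzero object $A$ with a morphism $\mu\colon A\otimes A\to A$ in the centre satisfying \eqref{eq:frob} and $\mu\sigma_{A,A}=\mu$. No unit is required. By Lemma~\ref{lem:identities}, $L$ is an example. For trivial $\CC$, that is, on Hilbert spaces, such algebras were studied by Abramsky and Heunen~\cite{AH} and by Poinsot~\cite{Poi}.

\begin{proposition}\label{prop:block}
Let $A$ be a commutative Frobenius algebra in $\Zc{\CC}$. Then there is a morphism $v\colon\un\to A$ in $\ind{\CC}$ such that $p=\mu(v\otimes\iota)=\mu(\iota\otimes v)$ is a nonzero projection, $pv=v$, and the range $Q$ of $p$, with the restriction of $\mu$ and the unit $v$, is an irreducible $Q$-system in $\CC$.
\end{proposition}

\bp
Consider the weakly closed unital algebra
$$
N=\{x\in\End_{\ind{\CC}}(A)\mid x\mu=\mu(x\otimes\iota)\}.
$$
If $x\in N$, then $x\otimes\iota$ commutes with $(\mu\otimes\iota)(\iota\otimes\mu^*)=\mu^*\mu$, so $(x\otimes\iota)\mu^*\mu=\mu^*x\mu$. Multiplying by $\mu^*$ on the right we get $(x\otimes\iota)\mu^*=\mu^*x$, that is, $x^*\in N$. Thus $N$ is a von Neumann algebra.

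For $\xi$ in the Hilbert space $H=\Mor_{\ind{\CC}}(\un,A)$ put $\lambda(\xi)=\mu(\xi\otimes\iota)$. Then
$$
\lambda(\xi)\in N,\qquad\|\lambda(\xi)\|\le\|\xi\|,\qquad x\lambda(\xi)=\lambda(x\xi)\quad(x\in N),
$$
so $\lambda(H)$ is a left ideal in $N$. Since $\sigma_{A,A}(\xi\otimes\iota)=\iota\otimes\xi$, we also have $\lambda(\xi)=\mu(\iota\otimes\xi)$.

We claim that $\lambda(H)$ contains a nonzero positive element. As $\mu\ne0$, its restriction to $X_0\otimes A$ is nonzero for some subobject $X_0\in\CC$ of $A$. By Frobenius reciprocity, for $X=\bar X_0$ there is $\zeta\colon\un\to X\otimes A$ such that $T=(\iota_X\otimes\mu)(\zeta\otimes\iota_A)\ne0$. From $\mu^*\mu=(\iota\otimes\mu)(\mu^*\otimes\iota)$ we get
$$
T^*T=\lambda(\xi_0),\qquad\text{where}\quad\xi_0=(\zeta^*\otimes\iota_A)(\iota_X\otimes\mu^*)\zeta\in H,
$$
which proves the claim.

Being a left ideal, $\lambda(H)$ then contains a nonzero spectral projection $\lambda(\xi)$ of $T^*T$. If $p_1,\dots,p_n\in N$ are nonzero mutually orthogonal subprojections of $\lambda(\xi)$, then $p_i=\lambda(p_i\xi)$, whence
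$$
n\le\sum_i\|p_i\xi\|^2\le\|\xi\|^2 .
$$
Therefore $\lambda(\xi)$ dominates a minimal projection $p$ of $N$. Put $v=p\xi$, so that $p=\lambda(v)$ and $pv=v$.

By associativity, $p\mu=\mu(p\otimes\iota)=\mu(\iota\otimes p)$. Hence $\mu$ restricts to a product $m$ on $Q$ which satisfies \eqref{eq:frob} and has unit $v$. The pair $(m^*v,m^*v)$ solves the conjugate equations for $Q$, so $Q\in\CC$. Finally, let $\eta\in H$ satisfy $p\eta=\eta$. Then $\lambda(\eta)p=p\lambda(\eta)=\lambda(\eta)$, so $\lambda(\eta)\in pNp=\C p$, and $\eta=\mu(\eta\otimes v)=\lambda(\eta)v\in\C v$.
\ep

\bigskip

\section{Braided functors between centres}\label{sec:functors}

For rigid C$^*$-tensor categories $\DD$ and $\EE$ we have a fully faithful braided functor
$$
\Zc{\DD}\to\Zc{(\DD\boxtimes\EE)},\qquad Z\mapsto Z\boxtimes\un,\quad c_{Y\boxtimes X}=c_Y\boxtimes\iota_X .
$$
Up to Morita equivalence there are no other examples.

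\begin{theorem}\label{thm:functors}
Let $\CC$ and $\DD$ be rigid C$^*$-tensor categories and $\Theta\colon\Zc{\DD}\to\Zc{\CC}$ be a normal unitary braided tensor functor. Then there are a rigid C$^*$-tensor category $\EE$ and a Morita context $(\BB,\Psi)$ between $\CC$ and $\DD\boxtimes\EE$ such that $\Theta$ is unitarily monoidally isomorphic to $Z\mapsto\Theta_{\BB,\Psi}(Z\boxtimes\un)$. In particular, $\Theta$ is fully faithful.

Every unitary braided equivalence $\Zc{\DD}\to\Zc{\CC}$ is unitarily monoidally isomorphic to $\Theta_{\BB,\Phi}$ for a Morita context $(\BB,\Phi)$ between $\CC$ and $\DD$.
\end{theorem}

For fusion categories a factorisation of this kind can be deduced from M\"uger's centraliser theorem~\cite{Mu2} and the results of~\cite{DMNO}. Our proof has two steps, linked by the following notion.

Let $\BB$ be connected, and let $\Phi_s\colon\DD\to\BB_{ss}$ be a unitary tensor functor for every $0$-cell $s$. A \emph{lift} of $(\Phi_s)_s$ assigns to every $Z\in\Zc{\DD}$ a unitary half-braiding
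$$
\gamma^Z_X\colon X\otimes\Phi_t(Z)\to\Phi_s(Z)\otimes X\qquad(X\in\BB_{st})
$$
in such a way that
\begin{itemize}
\item $\gamma^Z$ is natural with respect to the morphisms of $\Zc{\DD}$, and $\gamma_X^{Z\otimes Z'}=(\iota\otimes\gamma^{Z'}_X)(\gamma^Z_X\otimes\iota)$;
\item $\gamma^Z_{\Phi_s(Y)}=\Phi_s(c^Z_Y)$ for all $s$ and all $Y\in\DD$.
\end{itemize}
The first condition says that $Z\mapsto((\Phi_s(Z))_s,\gamma^Z)$ is a tensor functor $\Zc{\DD}\to\Zc{\BB}$. Throughout this section $J$, $L$, $\mu$, $\kappa$, $j_Y$ and $U_k$ refer to the category $\DD$.

\subsection{From braided functors to lifts}

\begin{proposition}\label{prop:exist}
For every normal unitary braided tensor functor $\Theta\colon\Zc{\DD}\to\Zc{\CC}$ there are an irreducible $Q$-system $Q\in\CC$, a unitary tensor functor $\Phi\colon\DD\to\CC_Q$ and a lift $\gamma$ of $\Phi$ such that $\Sigma\Theta$ is unitarily monoidally isomorphic to $Z\mapsto(\Phi(Z),\gamma^Z)$.
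\end{proposition}

\bp
We keep the notation $\mu$ and $\kappa$ for the images of these morphisms under $\Theta$. Since $\Theta$ is unitary and braided, they still satisfy the identities of Lemma~\ref{lem:identities}. In particular, $A=\Theta(L)$ is a commutative Frobenius algebra. Let $v$, $p$ and $Q$ be given by Proposition~\ref{prop:block}.

For $Y\in\ind{\DD}$, let $T(Y)\in\ind{\CC}$ be the object underlying $\Theta J(Y)$. Then $T$ is a normal unitary functor. By \eqref{eq:comm} and naturality of the braiding in the first variable,
$$
p_Y:=\mu_{\un,Y}(v\otimes\iota)=\mu_{Y,\un}(\iota\otimes v)\in\End(T(Y)).
$$
These morphisms are natural in $Y$, and associativity gives
\begin{equation}\label{eq:pY}
p_{Y\otimes Y'}\,\mu_{Y,Y'}=\mu_{Y,Y'}(p_Y\otimes\iota)=\mu_{Y,Y'}(\iota\otimes p_{Y'}).
\end{equation}
Hence $p_Y=\mu_{\un,Y}(p\otimes\iota)\mu_{\un,Y}^*$ is self-adjoint, and $p_Y^2=\mu_{\un,Y}(pv\otimes\iota)=p_Y$. Let $\Phi(Y)$ be the range of $p_Y$, so that $\Phi(\un)=Q$.

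By \eqref{eq:pY}, the morphisms $\mu_{Y,Y'}$ restrict to morphisms $\Phi(Y)\otimes\Phi(Y')\to\Phi(Y\otimes Y')$ that again satisfy~\eqref{eq:frob}. Thus $\Phi(Y)$ is a unitary $Q$-bimodule, with $m^l=\mu_{\un,Y}$ and $m^r=\mu_{Y,\un}$, and $\mu_{Y,Y'}$ is a coisometric bimodule morphism with
$$
\mu_{Y,Y'}^*\mu_{Y,Y'}=(\mu_{Y,\un}\otimes\iota)(\iota\otimes\mu_{\un,Y'}^*)=(m^r\otimes\iota)(\iota\otimes m^{l*}).
$$
It therefore defines a unitary $\Phi(Y)\otimes_Q\Phi(Y')\to\Phi(Y\otimes Y')$, and $\Phi$ becomes a normal unitary tensor functor $\ind{\DD}\to\ind{\CC_Q}$. As tensor functors preserve conjugates, $\Phi$ maps $\DD$ into $\CC_Q$. By normality, it is the extension of its restriction to $\DD$.

Now take $Z\in\Zc{\DD}$ and put $W=\Theta(Z)$. Composing \eqref{eq:k1} for $Y'=\un$ with $\iota\otimes v$, we get $\kappa_{Z,Y}\,p_{Z\otimes Y}=(\iota_W\otimes p_Y)\kappa_{Z,Y}$. So $\kappa_{Z,Y}$ restricts to a unitary $\Phi(Z\otimes Y)\to W\otimes\Phi(Y)$. In particular, we have unitaries
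$$
\theta_Z=\kappa_{Z,\un}\colon\Phi(Z)\to W\otimes Q=\Sigma\Theta(Z),
$$
natural in $Z$. They are right $Q$-linear by \eqref{eq:k1} for $Y=Y'=\un$, and left $Q$-linear by \eqref{eq:k2} for $Y=\un$. Another case of \eqref{eq:k1} reads
\begin{equation}\label{eq:ident}
\kappa_{Z,Y}\,\mu_{Z,Y}=(\iota_W\otimes m^l)(\theta_Z\otimes\iota_{\Phi(Y)}).
\end{equation}
Together with \eqref{eq:k3} this gives
$$
\theta_{Z\otimes Z'}\,\mu_{Z,Z'}=(\iota_W\otimes\theta_{Z'}m^l)(\theta_Z\otimes\iota)=(\iota_W\otimes m^l)(\theta_Z\otimes\theta_{Z'}),
$$
so $\theta$ is monoidal.

Let $\gamma^Z$ be the half-braiding of $\Sigma\Theta(Z)$ transported to $\Phi(Z)$ by $\theta_Z$. The first condition on a lift then holds. By \eqref{eq:ident}, the composite identification
$$
\Phi(Z\otimes Y)\cong\Phi(Z)\otimes_Q\Phi(Y)\cong\Sigma(W)\otimes_Q\Phi(Y)\cong W\otimes\Phi(Y)
$$
is $\kappa_{Z,Y}$. In view of \eqref{eq:Sch}, the second condition $\gamma^Z_{\Phi(Y)}=\Phi(c^Z_Y)$ therefore means that
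$$
(\iota_W\otimes m^r)(c^W_{\Phi(Y)}\otimes\iota_Q)(\iota\otimes\theta_Z)=\kappa_{Z,Y}\,\Phi(c^Z_Y)\,\mu_{Y,Z}.
$$
This is the restriction of \eqref{eq:k2} to $\Phi(Y)\otimes\Phi(Z)$.
\ep

\subsection{Splitting of lifts}

Let $\gamma$ be a lift of a family $\Phi_s\colon\DD\to\BB_{ss}$. For $X\in\BB_{st}$ and $Y\in\ind{\DD}$ put
\begin{equation}\label{eq:beta}
\beta_{X,Y}=(\Phi_s(j_Y)^*\otimes\iota)\,\gamma^{J(Y)}_X\,(\iota\otimes\Phi_t(j_Y))\colon X\otimes\Phi_t(Y)\to\Phi_s(Y)\otimes X .
\end{equation}
These morphisms are natural in both variables. Write $q_X=\beta_{X,\un}\in\End(X)$, and let $\EE_{st}\subset\BB_{st}$ be the full subcategory of objects $X$ with $q_X=\iota$.

\begin{proposition}\label{prop:split}
The categories $\EE_{st}$ form a connected rigid C$^*$-$2$-category, and the following hold.
\begin{enumerate}
\item[(i)] For $X\in\EE_{st}$ the morphisms $\beta_{X,Y}$ are unitary and multiplicative in each variable, and $\beta_{X,Z}=\gamma^Z_X$ for all $Z\in\Zc{\DD}$.
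\item[(ii)] The functor $\DD\boxtimes\EE_{st}\to\BB_{st}$, $Y\boxtimes X\mapsto\Phi_s(Y)\otimes X$, is an equivalence.
\end{enumerate}
\end{proposition}

\bp
We omit $\Phi_s$ when it is applied to morphisms. Since $\mu^*_{Y,Y'}$ is an isometry in $\Zc{\DD}$, we have
$$
\gamma_X^{J(Y\otimes Y')}=(\mu\otimes\iota)(\iota\otimes\gamma_X^{J(Y')})(\gamma_X^{J(Y)}\otimes\iota)(\iota\otimes\mu^*).
$$
By the first identity in \eqref{eq:j}, this implies that for every $X$
$$
\beta_{X,Y\otimes Y'}=(\iota\otimes\beta_{X,Y'})(\beta_{X,Y}\otimes\iota).
$$
In particular $q_X^2=q_X$, so $q_X\in\{0,\iota\}$ for simple $X$. By naturality, $\EE_{st}$ is closed under direct sums and subobjects, and any $X$ with $q_X\ne0$ has a simple subobject in $\EE_{st}$.

Let $X\in\EE_{st}$. As $\gamma^L_X$ is unitary, $q_X=\iota$ implies $\gamma^L_X(\iota\otimes j)=j\otimes\iota$. The second identity in \eqref{eq:j} then gives
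$$
\gamma^{J(Y)}_X(\iota\otimes j_Yj_Y^*)=(\mu_{\un,Y}\otimes\iota)(\iota\otimes\gamma_X^{J(Y)})\big(\gamma^L_X(\iota\otimes j)\otimes\iota\big)=(j_Yj_Y^*\otimes\iota)\gamma_X^{J(Y)}.
$$
Hence $\beta_{X,Y}$ is unitary and $\gamma^{J(Y)}_X(\iota\otimes j_Y)=(j_Y\otimes\iota)\beta_{X,Y}$. It follows that for an arbitrary $X'\in\BB_{rs}$
\begin{equation}\label{eq:multX}
\beta_{X'\otimes X,Y}=(\beta_{X',Y}\otimes\iota)(\iota\otimes\beta_{X,Y}),\qquad q_{X'\otimes X}=q_{X'}\otimes\iota .
\end{equation}
Since $\kappa_{Z,\un}$ is a unitary in $\Zc{\DD}$, the third identity in \eqref{eq:j} gives
$$
\beta_{X,Z}=(\iota\otimes j^*\otimes\iota)\gamma^{Z\otimes L}_X(\iota\otimes\iota\otimes j)=(\iota\otimes q_X)\gamma^Z_X=\gamma^Z_X .
$$
This proves (i).

The units belong to $\EE$, and by \eqref{eq:multX} $\EE$ is closed under tensor products. If $X\in\EE_{st}$ is simple, then $\bar X\otimes X$ contains the unit, so $q_{\bar X}\otimes\iota=q_{\bar X\otimes X}\ne0$ and $\bar X\in\EE_{ts}$. Thus $\EE$ is rigid. Its connectedness will follow from~(ii).

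Take $Y\in\DD$ and $X\in\EE_{ss}$, and let $P\in\DD(Y)$ be the projection onto the $\un$-isotypic component. The second condition on a lift and \eqref{eq:cj} give $q_{\Phi_s(Y)}=\Phi_s(P)$. By naturality of $q$ and \eqref{eq:multX}, every morphism $f\colon\un\to\Phi_s(Y)\otimes X$ satisfies $f=(\Phi_s(P)\otimes\iota)f$. So the map
$$
\DD(\un,Y)\otimes\Mor(\un,X)\to\Mor(\un,\Phi_s(Y)\otimes X)
$$
is bijective. Applying this to $Y=\bar Y_1\otimes Y_2$ and $X=X_2\otimes\bar X_1$, with $X_1,X_2\in\EE_{st}$, and using Frobenius reciprocity, we see that the functor in (ii) is fully faithful.

It remains to show that every simple $X\in\BB_{st}$ is a subobject of an object in its image. The isometry $\gamma^L_X(\iota\otimes j)\colon X\to\Phi_s(L)\otimes X$ has a nonzero component
$$
g\colon X\to\Phi_s(U_k\otimes\bar U_k)\otimes X
$$
for some $k$. By the second condition on a lift and the second identity in \eqref{eq:cj},
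$$
q_{\Phi_s(\bar U_k)\otimes X}=\big((j^*\otimes\iota)c^L_{\bar U_k}\otimes\iota_X\big)\big(\iota\otimes\gamma^L_X(\iota\otimes j)\big)=(r_k^*\otimes\iota\otimes\iota_X)(\iota\otimes g).
$$
Up to a nonzero scalar this is the image of $g$ under Frobenius reciprocity, so it is nonzero. Therefore $\Phi_s(\bar U_k)\otimes X$ has a simple subobject $X'\in\EE_{st}$, and $X$ embeds into $\Phi_s(U_k)\otimes X'$.
\ep

\bp[Proof of Theorem~\ref{thm:functors}]
Take $Q$, $\Phi$ and $\gamma$ from Proposition~\ref{prop:exist}, and apply Proposition~\ref{prop:split} to the tensor category $\CC_Q$. We get a full rigid subcategory $\EE\subset\CC_Q$ and a unitary equivalence
$$
\Psi\colon\DD\boxtimes\EE\to\CC_Q,\qquad Y\boxtimes X\mapsto\Phi(Y)\otimes_QX .
$$
Since $\beta$ is natural and multiplicative in each variable, the unitaries $\iota\otimes\beta_{X,Y'}\otimes\iota$ form a tensor structure on~$\Psi$. So $(\BB^Q,\Psi)$ is a Morita context between $\CC$ and $\DD\boxtimes\EE$.

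The object $\Psi_*(Z\boxtimes\un)$ is $\Phi(Z)$, with the half-braiding that equals $\Phi(c^Z_Y)$ on $\Phi(Y)$ and $\beta_{X,Z}$ on $X\in\EE$. In both cases it coincides with $\gamma^Z$, and these objects generate $\CC_Q$. Hence $\Psi_*(\cdot\boxtimes\un)\cong\Sigma\Theta$, which is the first assertion.

If $\EE$ has a simple object $X\not\cong\un$, then the regular half-braiding of $\DD\boxtimes\EE$ with coefficient $\un\boxtimes X$ contains $\un\boxtimes X$, so it is not of the form $Z\boxtimes\un$. Thus, if $\Theta$ is an equivalence, $\EE$ is trivial, $\Phi$ is an equivalence, and $\Theta\cong\Theta_{\BB^Q,\Phi}$.
\ep

\bigskip

\section{Morita equivalence and the Brauer--Picard group}\label{sec:morita}

\subsection{Uniqueness of the context}

Together with Theorem~\ref{thm:functors}, the next result is the counterpart of \cite[Theorem~1.1]{ENO10}.

\begin{theorem}\label{thm:unique}
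Consider two Morita contexts between $\CC$ and $\DD$, with bimodule categories $\mathcal M_1$, $\mathcal M_2$ and braided equivalences $\Theta_1$, $\Theta_2$. There is a canonical bijection between the unitary isomorphism classes of unitary bimodule equivalences $\mathcal M_1\to\mathcal M_2$ and the unitary monoidal natural isomorphisms $\Theta_1\to\Theta_2$.
\end{theorem}

\bp
We may assume that the contexts are $(\BB^{Q_s},\Phi_s)$, $s=1,2$. Both are then contained in the $2$-category $\BB$, with $0$-cells $0,1,2$, of bimodules over $\un$, $Q_1$, $Q_2$. Let $\BB'$ be its part with $0$-cells $1,2$. We identify each of the two sets with the set of lifts of $(\Phi_1,\Phi_2)$ in $\BB'$.

By Theorem~\ref{thm:NY} there are unitary tensor functors $\Gamma_s\colon\Zc{\DD}\to\Zc{\BB'}$ with $\res_s\Gamma_s=\Phi_{s*}$. We can ask for equality here, since half-braidings can be transported along unitaries. The functor $\Theta_s$ is the composition of $\Gamma_s$ with the equivalence $\Zc{\BB'}\simeq\Zc{\BB}\simeq\Zc{\CC}$. So unitary monoidal isomorphisms $\Theta_1\to\Theta_2$ correspond to such isomorphisms $\Gamma_1\to\Gamma_2$, and hence to such isomorphisms $\eta\colon\res_2\Gamma_1\to\Phi_{2*}$. Transporting $\Gamma_1$ along $(\iota,\eta)$ we get a lift. Conversely, a lift is a tensor functor $\Gamma$ with $\res_s\Gamma=\Phi_{s*}$ for both $s$. As $\res_1$ is an equivalence, there is a unique isomorphism $\Gamma_1\to\Gamma$ of the form $(\iota,\eta)$, and it is unitary and monoidal. This is the first identification.

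Next, $X\mapsto\cdot\otimes X$ is an equivalence between $\BB_{12}$ and the category of unitary $\CC$-module functors $\BB_{01}\to\BB_{02}$, with inverse given by evaluation at $Q_1$, see \cite[Proposition~7.11.1]{EGNO} and \cite{NYmor}. So classes of bimodule equivalences are the same as unitary isomorphism classes of pairs $(X,\beta)$, where $X\in\BB_{12}$ is invertible and
$$
\beta_Y\colon X\otimes\Phi_2(Y)\to\Phi_1(Y)\otimes X
$$
are unitaries, natural and multiplicative in $Y$.

Given such a pair, tensoring with $X$ and $\bar X$ identifies $\BB'$ with the $2$-category all four corners of which are $\BB_{11}$. The object $X$ becomes the unit, and $\beta$ identifies the tensor functor $X\otimes\Phi_2(\cdot)\otimes\bar X$ with $\Phi_1$. Using the half-braiding of $\Phi_{1*}(Z)$ in all four corners, we obtain a lift $\gamma$ with $\gamma^Z_X=\beta_Z$. It is the only lift with this property, because the value of a half-braiding on $X$ determines that on $\bar X$, and $X$, $\bar X$ and $\BB_{11}$ generate $\BB'$. By naturality of $\beta$, formula \eqref{eq:beta} for this lift gives $\beta_{X,Y}=\beta_Y$. In particular, $X\in\EE_{12}$.

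Conversely, let $\gamma$ be any lift. As $\Phi_s$ is an equivalence, Proposition~\ref{prop:split}(ii) shows that the unit is the only simple object of $\EE_{ss}$. For simple $X,X'\in\EE_{12}$, the objects $\bar X\otimes X'$ and $X'\otimes\bar X$ are therefore nonzero multiples of the units. It follows that the nonzero category $\EE_{12}$ has only one simple object $X$ up to isomorphism, and that $X$ is invertible. By Proposition~\ref{prop:split}(i), $(X,\beta_{X,\cdot})$ is a pair as above, and $\gamma^Z_X=\beta_{X,Z}$. The two constructions are thus inverse to each other.
\ep

Let $\BrPic(\CC)$ be the group of unitary equivalence classes of invertible $\CC$-bimodule categories, and let $\Aut^{\mathrm{br}}(\Zc{\CC})$ be the group of unitary braided autoequivalences modulo unitary monoidal isomorphisms.

\begin{corollary}\label{cor:brpic}
The map $\BB_{01}\mapsto\Theta_{\BB,\Phi}$ is a bijection between the classes of invertible $\CC$-$\DD$-bimodule categories and the classes of unitary braided equivalences $\Zc{\DD}\to\Zc{\CC}$. For $\DD=\CC$ it is a group isomorphism
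$$
\BrPic(\CC)\cong\Aut^{\mathrm{br}}(\Zc{\CC}).
$$
\end{corollary}

\bp
The map is well defined and injective by Theorem~\ref{thm:unique}, and surjective by Theorem~\ref{thm:functors}. Two composable contexts can be described by $Q$-systems in the middle category, and so placed in one $2$-category with $0$-cells $0,1,2$. The relative tensor product of $\BB_{01}$ and $\BB_{12}$ is then $\BB_{02}$, see \cite[Section~4]{NYmor}. Multiplicativity follows from $\res_0\res_2^{-1}\cong(\res_0\res_1^{-1})(\res_1\res_2^{-1})$.
\ep

\subsection{Nonunitary equivalences}

In the next theorem $\Zc{\CC}$ still consists of unitary half-braidings, but the equivalence in (iii) is not assumed to respect the involution or any topology.

\begin{theorem}\label{thm:iff}
For rigid C$^*$-tensor categories $\CC$ and $\DD$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\CC$ and $\DD$ are weakly Morita equivalent;
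\item[(ii)] $\Zc{\CC}$ and $\Zc{\DD}$ are unitarily braided equivalent;
\item[(iii)] $\Zc{\CC}$ and $\Zc{\DD}$ are equivalent as $\C$-linear braided monoidal categories.
\end{enumerate}
Moreover, any equivalence as in {\rm(iii)} is isomorphic, as a functor, to induction along the imprimitivity bimodule between $C^*(\Tub(\CC))$ and $C^*(\Tub(\DD))$ defined by a Morita context. In particular, it gives a homeomorphism between the spectra of these C$^*$-algebras.
\end{theorem}

The proof uses Reutter's polar decomposition of monoidal equivalences~\cite[Theorem~2.2]{Reu}, which applies once we know the following.

\begin{lemma}\label{lem:linear}
Every $\C$-linear equivalence $\Theta$ between the categories of nondegenerate $*$-representations of two C$^*$-algebras is naturally isomorphic to a unitary equivalence.
\end{lemma}

\bp
Choose a generator $P$ of the source, that is, an object with a nonzero morphism into every nonzero object. Then $P'=\Theta(P)$ is a generator of the target. The functor $\Mor(P,\cdot)$ is a unitary equivalence onto the category of self-dual Hilbert $\End(P)$-modules, whose morphisms are all bounded module maps, and similarly for $P'$, see \cite{GLR,Pas}.

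By a theorem of Okayasu~\cite{Oka}, any algebra isomorphism of von Neumann algebras is a $*$-isomorphism followed by conjugation by an invertible element. So $\Theta(x)=h\pi(x)h^{-1}$ for a $*$-isomorphism $\pi\colon\End(P)\to\End(P')$ and an invertible $h\in\End(P')$. By the previous paragraph, $\pi$ extends to a unitary equivalence $\Theta_0$ with $\Theta_0(P)=P'$. The maps
$$
\Mor(P',\Theta_0(Z))\to\Mor(P',\Theta(Z)),\qquad\Theta_0(f)\mapsto\Theta(f)h,
$$
are bijective, $\End(P')$-linear and natural in $Z$. They are bounded, since by the same theorem $\Theta$ is bounded on $\End(P\oplus Z)$. Hence they come from natural isomorphisms $\Theta_0(Z)\to\Theta(Z)$.
\ep

\bp[Proof of Theorem~\ref{thm:iff}]
Conditions (i) and (ii) are equivalent by Theorems~\ref{thm:NY} and~\ref{thm:functors}, and (ii) implies (iii). Let $\Theta$ be an equivalence as in (iii). By Lemma~\ref{lem:linear} we may assume that it preserves the involution. Write its tensor structure in the polar form $\Theta_2=ua$. The factors $u$ and $a$ are natural. As $\Theta$ is an equivalence, $a$ comes from a natural family of positive invertible endomorphisms $a_{W,W'}$ of $W\otimes W'$, defined for all objects of the target. By naturality,
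$$
\Theta_2(\Theta_2\otimes\iota)=u(u\otimes\iota)\cdot a_{W\otimes W',W''}(a_{W,W'}\otimes\iota),
$$
and the last two factors commute. So $u(u\otimes\iota)$ is the unitary part of the left side. Similarly, $u(\iota\otimes u)$ is the unitary part of $\Theta_2(\iota\otimes\Theta_2)$, whence $u(u\otimes\iota)=u(\iota\otimes u)$. Since the braidings are unitary, taking unitary parts in $\Theta(\sigma)\Theta_2=\Theta_2\sigma$ gives $\Theta(\sigma)u=u\sigma$. Thus $(\Theta,u)$ is a unitary braided equivalence, and (ii) holds.

By Theorem~\ref{thm:functors} the underlying functor is isomorphic to some $\Theta_{\BB,\Phi}$. The latter passes from one corner of the linking algebra $C^*(\Tub(\BB))$ to the other, so it is the induction functor.
\ep

\begin{remark}
Ind-objects cannot be avoided. Let $\CC$ be the category of finite dimensional Hilbert spaces graded by an infinite finitely generated simple group. Such a group has no nontrivial finite conjugacy classes and, by Malcev's theorem, no nontrivial finite dimensional representations. So the centre of $\CC$ itself is trivial, although $\CC$ is not Morita equivalent to the trivial category.

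Nor can the braiding be forgotten, even for fusion categories. For a nontrivial $3$-cocycle on $\mathbb Z/3$, the centre of the corresponding pointed category $\CC$ is given by a nondegenerate quadratic form on $\mathbb Z/9$. The centre of $\CC^{\otimes\mathrm{op}}$ is the same tensor category with the reverse braiding. The two are not braided equivalent, as $-1$ is not a square modulo $9$.
\end{remark}

\subsection{Drinfeld doubles}

For a compact quantum group $G$, the category $\Zc{(\Rep G)}$ is the category of unitary representations of the Drinfeld double of $G$, see \cite[Section~3.1]{NYtube}. By Theorem~\ref{thm:iff}, the doubles of $G_1$ and $G_2$ have braided equivalent representation categories exactly when $G_1$ and $G_2$ are categorically Morita equivalent, a relation described in terms of commuting actions in~\cite{NYmor}.

A category $\CC$ is \emph{torsion-free} if $\modQ$ is equivalent to $\CC$ as a module category for every irreducible $Q$-system $Q$, cf.~\cite{ADC}. By a result of Voigt~\cite{Voi}, see also~\cite{ADC}, this holds for the Temperley--Lieb categories $\Rep\SU_q(2)$.

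\begin{corollary}
If $\CC$ is torsion-free, then every unitary braided equivalence $\Zc{\DD}\to\Zc{\CC}$ is induced by a unitary monoidal equivalence $\DD\to\CC$. In particular, for $q\in(0,1)$ the braided category of unitary representations of the double of $\SU_q(2)$ determines $q$, and its group $\Aut^{\mathrm{br}}$ is trivial.
\end{corollary}

\bp
Write the equivalence as $\Theta_{\BB,\Phi}$. Let $X\in\BB_{01}$ correspond to $\un$ under a module equivalence $\BB_{01}\simeq\CC$. Then $X\otimes\bar X\cong\un$, so $X$ is invertible, and the half-braidings $c_X$ identify $\Theta_{\BB,\Phi}$ with $(X\otimes\Phi(\cdot)\otimes\bar X)_*$.

A unitary monoidal equivalence $\Rep\SU_{q'}(2)\to\Rep\SU_q(2)$ preserves $U_{1/2}$, the nontrivial simple object of least dimension, so $q'=q$. It also preserves the generating morphism $\un\to U_{1/2}\otimes U_{1/2}$ up to a phase, which can be absorbed into the identification of $U_{1/2}$ with its image. Hence it is isomorphic to the identity functor.
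\ep

\bigskip

\section{Lagrangian algebras}\label{sec:lagr}

Let $A$ be a commutative Frobenius algebra in $\Zc{\CC}$. An \emph{$A$-module} is an object $M$ of the centre with a coisometry $\nu\colon A\otimes M\to M$ in the centre such that $\nu(\iota\otimes\nu)=\nu(\mu\otimes\iota)$. It is \emph{local} if $\nu\sigma_{M,A}\sigma_{A,M}=\nu$, or equivalently, $\sigma_{M,A}\sigma_{A,M}\nu^*=\nu^*$. By analogy with~\cite{DMNO}, we call $A$ \emph{Lagrangian} if every local module is unitarily isomorphic to a direct sum of copies of $A$.

For an irreducible $Q$-system $Q$, apply the construction of Section~\ref{sec:reg} to $\BB^Q$ and $t=1$. We get a commutative Frobenius algebra
$$
L_Q=\res_0J(\un)=\bigoplus_{k\in I_{01}}U_k\otimes_Q\bar U_k\in\Zc{\CC}.
$$
As an object this is $Z_{\mathrm{reg}}(\modQ)$ of~\cite{NYdr,NYtube}. Note that $\Sigma(L_Q)$ is the algebra $L$ of the category $\CC_Q$.

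\begin{theorem}\label{thm:lagr}
The map $\modQ\mapsto L_Q$ is a bijection between the unitary equivalence classes of $\CC$-module categories defined by irreducible $Q$-systems and the unitary isomorphism classes of Lagrangian algebras in $\Zc{\CC}$.
\end{theorem}

From now on $J$, $L$ and $j_Y$ refer to $\CC$. We first record that $J(Y)$ is generated by $j_Y$.

\begin{lemma}\label{lem:cyclic}
Let $W,W'\in\Zc{\CC}$ and $Y\in\ind{\CC}$.
\begin{enumerate}
\item[(i)] A morphism $W\otimes J(Y)\to W'$ in the centre is determined by its composition with $\iota\otimes j_Y$, and a morphism $J(Y)\otimes W\to W'$ by its composition with $j_Y\otimes\iota$.
\item[(ii)] Let $i\colon Y\to W$ be an isometry in $\ind{\CC}$ with $(i^*\otimes\iota)c^W_k(\iota\otimes i)=0$ for all $k\ne e$. Then $i=\Xi j_Y$ for an isometry $\Xi\colon J(Y)\to W$ in the centre.
\end{enumerate}
\end{lemma}

\bp
(i) Assume $f(\iota\otimes j_Y)=0$, and let $f_k$ be the restriction of $f$ to $W\otimes U_k\otimes Y\otimes\bar U_k$. Since $f$ intertwines the half-braidings with $U_k$, \eqref{eq:cj} gives $(f_k\otimes\iota)(c^W_k\otimes\iota_Y\otimes r_k)=0$. So $f_k=0$ by Frobenius reciprocity. The second case reduces to the first, as $\sigma_{J(Y),W}(j_Y\otimes\iota)=(\iota\otimes j_Y)c^W_Y$.

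(ii) Consider the representation $\pi^\vee_W$ of $\Tub(\CC)$ on $\bigoplus_l\Mor(W,U_l)$ from~\cite[Section~2.3]{NYtube}. By formula~(2.2) there, its matrix coefficients at the vectors $\xi i^*$, $\xi\in\Mor(Y,U_l)$, depend on $(W,i)$ only through the morphisms $(i^*\otimes\iota)c^W_k(\iota\otimes i)$. By \eqref{eq:cj} they coincide with the matrix coefficients of $\pi^\vee_{J(Y)}$ at the vectors $\xi j_Y^*$. The latter vectors generate $\pi^\vee_{J(Y)}$ by (i). Hence $\xi j_Y^*\mapsto\xi i^*$ extends to an isometric intertwiner. It is given by composition with $\Xi^*$ for an isometry $\Xi$ in the centre, and $j_Y^*\Xi^*=i^*$.
\ep

\bp[Proof of Theorem~\ref{thm:lagr}]
We begin by showing that $L$ is Lagrangian. Applied to $\CC_Q$, this shows that every $L_Q$ is Lagrangian. Let $(M,\nu)$ be a local $L$-module, and put $P=\nu(j\otimes\iota)$. By associativity,
$$
P\nu=\nu(jj^*\otimes\iota)=\nu(\iota\otimes P).
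$$
So $P=P\nu\nu^*=PP^*$ is a projection, and the inclusion $i\colon Y\to M$ of its range satisfies
$$
\nu^*i=j\otimes i,\qquad\nu(\iota\otimes i)=j^*\otimes i .
$$
Locality now gives $j\otimes i=(\iota\otimes i)c^L_Y(\iota\otimes j)$, so by \eqref{eq:cj} $Y$ is a multiple of the unit. Since $\nu^*$ is an isometry in the centre, for $k\ne e$ we have
$$
(i^*\otimes\iota)c^M_k(\iota\otimes i)=(j^*\otimes i^*\otimes\iota)c_k^{L\otimes M}(\iota\otimes j\otimes i)=0 .
$$
Let $\Xi\colon J(Y)\to M$ be the isometry given by Lemma~\ref{lem:cyclic}(ii). The morphisms $\nu(\iota\otimes\Xi)$ and $\Xi\mu_{\un,Y}$ agree on $\iota\otimes j_Y$, so $\Xi$ is a module morphism. The morphism $(\iota-\Xi\Xi^*)\nu$ vanishes on $j\otimes\iota$, so it is zero and $\Xi$ is unitary. Thus $M\cong J(Y)$ is a direct sum of copies of $L$.

\smallskip

Next, let $A$ be any Lagrangian algebra, and take $Q\subset A$ from Proposition~\ref{prop:block}. The product of $A$ restricts to a nonzero morphism $\chi\colon\Sigma(A)=A\otimes Q\to Q$. It is $Q$-bilinear by associativity and commutativity. Under the identification $\Sigma(A)\otimes_Q\Sigma(A)=A\otimes A\otimes Q$, we have $\chi\otimes_Q\chi=\chi(\iota\otimes\chi)=\chi(\mu\otimes\iota)$. Replacing $\CC$ by $\CC_Q$ and $A$ by $\Sigma(A)$, and letting $\eps=\chi^*$, we may therefore assume that there is a nonzero morphism $\eps\colon\un\to A$ in $\ind{\CC}$ with
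$$
\mu^*\eps=\eps\otimes\eps ,
$$
and we have to prove that $A\cong L$.

Since $\mu^*$ is an isometry, $\|\eps\|=\|\eps\|^2$, so $\eps$ is an isometry. For $x=\mu(\eps\otimes\iota)=\mu(\iota\otimes\eps)$, the last identity in \eqref{eq:frob} and its adjoint give $\eps\otimes x=\mu^*x=x\otimes\eps$. Hence $x=\eps\eps^*x=\eps\eps^*$. The scalars $a_k=(\eps^*\otimes\iota)c^A_k(\iota\otimes\eps)$ satisfy $a_k^2=a_k$, because $\mu^*$ is an isometry in the centre. We claim that $a_k=0$ for $k\ne e$.

For any $Y$, consider the coisometry
$$
\nu=J(\eps^*\otimes\iota_Y)\kappa_{A,Y}^*\colon A\otimes J(Y)\to J(Y).
$$
By \eqref{eq:k3} and naturality of $\kappa$, both $\nu(\iota\otimes\nu)$ and $\nu(\mu\otimes\iota)$ equal $J(\eps^*\otimes\eps^*\otimes\iota)\kappa_{A\otimes A,Y}^*$, so $J(Y)$ is an $A$-module. By \eqref{eq:j}, $\nu^*j_Y=\eps\otimes j_Y$. Assume $a_k=1$ and take $Y=U_k$. Then $c^A_Y(\iota\otimes\eps)=\eps\otimes\iota$, so the double braiding fixes $\eps\otimes j_Y$. By Lemma~\ref{lem:cyclic}(i) it fixes $\nu^*$. Thus $J(Y)$ is local, hence a direct sum of copies of $A$. Consequently $\nu(\eps\otimes\iota)$ is a projection whose range contains one copy of $\un$ for each copy of $A$, and nothing else. But $\nu(\eps\otimes\iota)j_Y=\nu\nu^*j_Y=j_Y$, so this range contains $U_k$. Therefore $k=e$, as claimed.

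For $Y=\un$ the projection $\nu(\eps\otimes\iota)$ acts on $U_k\otimes\bar U_k$ as $\bar a_k$, so it equals $jj^*$. Hence the module $L$ is a single copy of $A$. After adjusting a phase we get a unitary $\Xi\colon L\to A$ in the centre with $\Xi j=\eps$. The morphisms $\mu^*\Xi$ and $(\Xi\otimes\Xi)\mu^*$ agree on $j$, so $\Xi$ is an isomorphism of algebras.

\smallskip

It remains to compare $L_Q$ and $L_{Q'}$. An equivalence of the module categories is given by an invertible $Q$-$Q'$-bimodule. It identifies $\BB^Q$ with $\BB^{Q'}$ and is the identity on $\CC$, so $L_Q\cong L_{Q'}$. Conversely, the minimal idempotents of the algebra $\Mor_{\ind{\CC}}(\un,L_Q)$ are the units of the $Q$-systems $U_k\otimes_Q\bar U_k$, $k\in I_{01}$. A unitary isomorphism of algebras $L_Q\to L_{Q'}$ therefore maps each of these $Q$-systems onto one of the corresponding summands of $L_{Q'}$. As recalled in Section~\ref{ssec:Q}, the modules over $U_k\otimes_Q\bar U_k$ form a module category equivalent to $\modQ$, and similarly for $Q'$. Hence $\modQ\simeq\modQ'$.
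\ep

\bigskip

\end{document}
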